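\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\cG}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Arg}{Arg}

\title{Dimers and winding under an invariance principle alone}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the winding field of the wired uniform spanning tree, or equivalently the Temperleyan dimer height function, on directed weighted planar graphs. If random walk converges to Brownian motion up to a time change, then with no further regularity assumption all centred correlation functions converge to those of the Gaussian free field. Every subsequential limit of the field as a distribution is the sum of the free field and an independent white noise, and the noise can be nonzero.

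Berestycki, Laslier and Ray obtained the free field by assuming also a crossing estimate at all scales above the mesh size $\delta$. For graphs of bounded density with edges of length $O(\delta)$, we show that this estimate is needed only above a scale $o(\delta^{1/3})$, and that this threshold is sharp. We also prove quenched convergence to the free field for ergodic conductances $c$ on $\Z^2$ with $\E[c+1/c]<\infty$.
\end{abstract}

\section{Introduction}

\subsection{Main results}

Pick a random spanning tree of a planar graph with wired boundary, and record at each vertex how much the branch leading to the boundary winds. By Temperley's bijection \cite{KPW}, this \textbf{winding field} is the height function of a dimer model. On the square lattice its fluctuations converge to the \textbf{Gaussian free field}, by a theorem of Kenyon \cite{Ken}.

Berestycki, Laslier and Ray \cite[Theorem 1.2]{BLR} extended this to directed weighted planar graphs $G^\delta$ with boundedly many vertices in each square of side $\delta$. Their two main hypotheses are an invariance principle for the random walk and a Russo--Seymour--Welsh crossing estimate at all scales down to $\delta$. They regard the first as essentially minimal and expect that the second can be weakened. In this paper we determine what the first implies by itself, and how much of the second is needed.

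Let $D$ be any bounded simply connected domain, let $h^\delta$ be the winding field in $D$, and put
\[
\bar h^\delta=h^\delta-\E h^\delta,\qquad C^\delta(z,w)=\E[\bar h^\delta(z)\bar h^\delta(w)].
\]
The covariance $C^\delta$ is always nonnegative. Let $\Phi$ be the Dirichlet Gaussian free field in $D$, with covariance $G_D(z,w)\sim-\log|z-w|$. We write (IP) for the assumption that random walk from the origin converges to Brownian motion as a curve modulo parametrisation. Precise definitions are in Section \ref{S:back}.

\begin{thm}\label{T:corr}
Assume \textup{(IP)}. For every $k\ge2$,
\[
\E\prod_{j=1}^k\bar h^\delta(z_j)\xrightarrow[\delta\to0]{}2^{k/2}\,\E\prod_{j=1}^k\Phi(z_j),
\]
uniformly on compact sets of $k$-tuples of distinct points of $D$.
\end{thm}

The right hand side is defined by Wick's formula. No crossing estimate, density bound or reversibility is assumed, and the variance of $h^\delta(z)$ may grow arbitrarily fast.

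Our second result identifies the possible limits of $\bar h^\delta$ as a distribution. White noise of intensity $\Sigma$, for a locally finite measure $\Sigma$ on $D$, is the centred Gaussian distribution $\xi_\Sigma$ with $\Var(\xi_\Sigma,\psi)=\int\psi^2d\Sigma$.

\begin{thm}\label{T:field}
Assume \textup{(IP)} and let $\delta\to0$ along a sequence.
\begin{enumerate}
\item[(i)] The variables $(\bar h^\delta,\psi)$ are tight for every $\psi\in C_c^\infty(D)$ if and only if $\iint_{S\times S}C^\delta$ is bounded for every compact $S\subset D$. In that case $\bar h^\delta$ is tight in $H^{-1-\eta}_{\rm loc}(D)$ for all $\eta>0$, and every subsequential limit has the law of $\sqrt2\,\Phi+\xi_\Sigma$ for some deterministic $\Sigma$, the two terms being independent. All moments of $(\bar h^\delta,\psi)$ converge along the subsequence.
\item[(ii)] The field $\bar h^\delta$ converges in law to $\sqrt2\,\Phi$ if and only if, for every compact $S\subset D$,
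\begin{equation}\label{E:U}
\lim_{\eps\to0}\limsup_{\delta\to0}\iint_{z,w\in S,\ |z-w|<\eps}C^\delta(z,w)\,dz\,dw=0 .
\end{equation}
\end{enumerate}
\end{thm}

We verify \eqref{E:U} in two settings. Given $r_\delta\to0$, write (CR) for the crossing estimate of \cite{BLR}, required only at scales larger than $r_\delta$. Let $L_\delta$ be the largest number of vertices incident to the edges met by a segment of length $r_\delta$.

\begin{thm}\label{T:third}
\begin{enumerate}
\item[(i)] If \textup{(IP)} and \textup{(CR)} hold and $r_\delta^2L_\delta\to0$, then $\bar h^\delta\to\sqrt2\,\Phi$. In particular, for graphs of bounded density with edges of diameter $O(\delta)$, it suffices that $r_\delta=o(\delta^{1/3})$.
\item[(ii)] Whenever $\liminf r_\delta/\delta^{1/3}>0$, there are connected spanning subgraphs of $\delta\Z^2$, with unit weights, which satisfy \textup{(IP)} and \textup{(CR)} but for which $\bar h^\delta$ does not converge to $\sqrt2\,\Phi$. For $r_\delta=\delta^{1/3}$ these fields are tight, and in every limit $\Sigma$ dominates a positive multiple of Lebesgue measure. For $r_\delta/\delta^{1/3}\to\infty$ they are not tight.
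\end{enumerate}
\end{thm}

The hypotheses of \cite[Theorem 1.2]{BLR} give $r_\delta=O(\delta)$ and $L_\delta=O(1)$, so part (i) contains that theorem. In the second setting no quantitative information on the walk is assumed at all.

\begin{thm}\label{T:erg}
Let $(c(e))$ be positive conductances on the edges of $\Z^2$ whose law is stationary, ergodic and invariant under a quarter turn, with $\E[c(e)+1/c(e)]<\infty$. Let $G^\delta$ be this network scaled by $\delta$. Then, for almost every environment, $\bar h^\delta\to\sqrt2\,\Phi$.
\end{thm}

\subsection{Discussion of the results}

\paragraph{Relation to earlier results.}
The closest work after \cite{BLR} is that of Ray and Yu \cite{RY}. For supercritical percolation clusters and Poisson--Delaunay triangulations they show that the crossing estimate fails with stretched exponentially small probability, so that in a bounded region it holds above a scale $\delta\log^C(1/\delta)$. They then explain how the method of \cite{BLR} gives the free field along dyadic mesh sizes. The extensions of \cite{BLR} to Riemann surfaces keep the crossing estimate down to the mesh size; see \cite{Bas} and the references there.

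Chelkak, Laslier and Russkikh \cite{CLR} prove convergence of height correlations on t-embeddings. Their setting includes non-Temperleyan graphs, but requires nondegeneracy assumptions at small scales. Under an invariance principle alone, Yadin and Yehudayoff \cite{YY} obtained the scaling limit of loop-erased random walk, and Dub\'edat and Gheissari \cite{DG} that of the height change on a torus. These are macroscopic observables, whereas $h^\delta(z)$ depends on all scales.

\paragraph{Scope.}
We treat the centred field in the interior of $D$. Under their stronger hypotheses, Berestycki, Laslier and Ray also obtain convergence in $H^{-1-\eta}(D)$ up to the boundary, information on the mean, and joint convergence with the tree. We do not address these refinements. Our proofs use neither SLE nor imaginary geometry.

\subsection{Overview of the proof}

\textbf{Step 1.} In the spirit of \cite{Ken,Dub}, we write joint cumulants of heights as traces. The operators involved have a random walk representation: they add up the values of a harmonic function $u$ at the signed crossings of a cut.

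\textbf{Step 2.} The walk may cross the cut an uncontrolled number of times near its tip. But $u$ vanishes at the tip, so we can move the cut onto a nodal line of $u$. The sum is then bounded by the local time at zero of a martingale. Only macroscopic information is used, and Theorem \ref{T:corr} follows.

\textbf{Step 3.} We prove a Lee--Yang type theorem for all planar bipartite dimer models. It bounds every cumulant of the tested field by its variance. Combined with the FKG inequality, it gives Theorem \ref{T:field}.

\textbf{Step 4.} It remains to bound a covariance. For Theorem \ref{T:third} we carry out Step 2 scale by scale. For Theorem \ref{T:erg} we use the primal and dual Green functions.

\subsection{Organisation of the paper}

Section \ref{S:back} contains definitions and random walk estimates. Theorems \ref{T:corr}--\ref{T:erg} are proved in Sections \ref{S:corr}--\ref{S:erg} respectively. Constants $c,C$ may change from line to line and never depend on $\delta$. We often omit the superscript $\delta$.

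\section{Background}\label{S:back}

\subsection{Assumptions on the graph}

Each $G^\delta$ is a loopless graph embedded in the plane with piecewise smooth edges, and every bounded set meets finitely many edges. Oriented edges $e=(e^-,e^+)$ carry nonnegative weights, which need not be symmetric. Normalising them gives the transition probabilities $p(e)$ of a random walk $X$, whose $n$th edge is denoted by $e_n=(X_n,X_{n+1})$. We suppose that from any vertex the walk almost surely leaves every bounded set. We view the walk as a curve running along the edges, and compare curves in the uniform distance modulo parametrisation.

\begin{itemize}
\item[(IP)] For some vertices $o_\delta\to0$ and every $R$, the walk from $o_\delta$, stopped on leaving $B(0,R)$, converges in law to Brownian motion from $0$ stopped in the same way.
\item[(CR)] There is $c>0$ with the following property. Take a horizontal or vertical $3\rho\times\rho$ rectangle with $\rho\ge r_\delta$, and the discs of radius $\rho/4$ centred in its two end squares. From any vertex of either disc, the walk visits a vertex of the other before leaving the rectangle with probability at least $c$.
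\end{itemize}

\subsection{Winding and height function}

Let $V$ be the set of vertices in $D$. An edge issuing from $V$ which meets $\partial D$ is cut at the first such point and called a boundary edge. The far ends of the boundary edges are identified to one vertex $\dagger$, where the walk is absorbed. We sample a spanning tree directed towards $\dagger$ with probability proportional to the product of its weights, and write $\gamma_v$ for its branch from $v$.

Fix a conformal map from $D$ to the upper half plane $\HH$ and transport the graph by it. The point $\infty$ plays the role of the marked boundary point. We may assume that no edge ends there, by displacing such an end slightly. Whenever we count winding, boundary edges are prolonged along $\R$ to $+\infty$.

Define $h(v)$ as the total increment of $\arg(z-v)$ along $\gamma_v$. By \cite[Lemmas 2.2 and 2.4]{BLR}, this is the intrinsic winding field of that paper, up to a global sign and a deterministic function. For $z\in D$, let $h(z)$ be the value at a nearest vertex of $V$.

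Drawing the dual graph cuts the faces into quadrilaterals, one for each corner $(x,f)$ formed by a vertex and a face. Let $a$ be interior to a quadrilateral whose vertex $v_a$ lies in $V$. Choose a ray from $a$ that crosses $\R$. Its part in $\overline\HH$ is the \textbf{cut}, and $a$ is the \textbf{tip}. For a curve avoiding $a$, let $\zeta_a$ be its signed number of crossings of the ray, counted positively from left to right. (Formally, $2\pi\zeta_a$ is the continuous increment of $\arg(z-a)$, minus the increment of a determination which jumps on the ray.) Set
\[
H(a)=\zeta_a(\gamma_{v_a}).
\]
Up to a deterministic constant, $2\pi H(a)$ is the winding of $\gamma_{v_a}$ around $a$, and it depends only on the quadrilateral. Letting $a\to v$ and averaging over the direction of approach gives
\begin{equation}\label{E:hH}
h(v)=\sum_a\theta_aH(a)+\text{a deterministic constant}.
\end{equation}
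Here we take one point $a$ in each corner at $v$, and $\theta_a\ge0$ is the angle of that corner, so $\sum_a\theta_a=2\pi$.

Let $f_0$ be the face adjacent to $\infty$. The Temperleyan graph $\cG$ has a black vertex for each element of $V$ and each face other than $f_0$, and a white vertex for each edge. Its edges are the primal and dual half-edges $(b,e)$ joining them. A primal half-edge has the weight $p$ of the corresponding outgoing edge, and a dual one has weight $1$. Matching every black vertex with its outgoing edge in the tree, or in the dual tree rooted at $f_0$, is a weight preserving bijection onto the perfect matchings $M$ of $\cG$ \cite{KPW}.

Let $s_a(b,e)$ be the value of $\zeta_a$ on the half-edge from $b$ to the midpoint of $e$; we allow $b=\dagger$. The correspondence between winding and height \cite{KPW} reads
\begin{equation}\label{E:KPW}
H(a)=\sum_{(b,e)\in M}s_a(b,e)+\text{a deterministic constant}.
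\end{equation}
A proof in our notation is included after Lemma \ref{L:R}. The sum is the usual dimer height function. It is deterministic on the outer face of $\cG$, which consists of the quadrilaterals at $\dagger$ and at $f_0$. We use two standard properties; see for instance \cite{CEP}.

\begin{itemize}
\item[(H1)] If two quadrilaterals share a black vertex, the difference of their heights takes at most two values, and these are consecutive.
\item[(H2)] The pointwise maximum and minimum of two height functions are height functions, and together they use the same dimers as the original pair. Hence the FKG and Holley inequalities apply. In particular $\Cov(H(a),H(b))\ge0$.
\end{itemize}

\subsection{Consequences of the invariance principle}

For a function $u$ on $V\cup\{\dagger\}$, put $du(e)=u(e^+)-u(e^-)$. We call $u$ harmonic in a set $N$ if $\sum_{e^-=x}p(e)\,du(e)=0$ at every vertex $x\in N$. The supremum norm $\|u\|_N$ and the oscillation $\osc_Nu$ are taken over the vertices of $N$ and their neighbours. Optional stopping gives the following fact, and the same with the inequality reversed.

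\begin{itemize}
\item[(P)] If $u$ is harmonic in $N$ and $w\in N$, there is a path from $w$, ending outside $N$ or at $\dagger$, along which $u\ge u(w)$.
\end{itemize}

The arguments of this subsection combine (P) with planarity, as in \cite{YY,BLR}.

\begin{lemma}\label{L:IP}
Assume \textup{(IP)}. If vertices $w_\delta$ converge to $w\in\overline\HH$, the walk from $w_\delta$ converges to Brownian motion from $w$ stopped on $\R$. The diameters of the edges and faces meeting a given bounded set tend to zero uniformly.
\end{lemma}

\begin{proof}
We begin in the original plane. With positive probability Brownian motion closes a circuit in any given annulus, in a way that is stable under small perturbations. So for small $\delta$ the graph has a cycle around this annulus. By planarity, edges are locally uniformly small.

Let $w_\delta\to w$ and fix $r,\eta>0$. Let $Y$ be the first vertex that the walk from $o_\delta$ visits after meeting $\overline B(w,\eps)$. It exists with probability tending to one, and the walk from $Y$ converges to a Brownian motion started in $\overline B(w,\eps)$. For small $\eps$, this walk closes a circuit around $B(w,\eps)$ before leaving $B(w,r)$ with probability at least $1-\eta$. By (P) and optional stopping, $\E u(Y)\ge u(w_\delta)-\eta$ for every $u$ with values in $[0,1]$ which is harmonic in $B(w,r)$. Hence the exit laws of $B(w,r)$ from $Y$ and from $w_\delta$ are within $\eta$ in total variation. Coupling the walks after their exit and letting $r,\eta\to0$ gives the invariance principle from $w_\delta$.

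A walk near $\partial D$ is very likely to close a small circuit around a boundary point, and thus to be absorbed before moving far. Connected subsets of $D$ of small diameter have images of uniformly small spherical diameter, by Beurling's estimate. The first claim now follows from conformal invariance of Brownian motion.

Consequently the graph contains paths close to any given finite family of horizontal segments in $\HH$ and vertical segments ending on $\R$. These paths confine the edges and faces.
\end{proof}

Call a disc of radius $\rho$ \textbf{regular}, with constant $c$, if the following two conditions hold. First, the edges and faces meeting it have diameter at most $\rho/1000$. Second, for each segment in the disc starting at a vertex, with probability at least $c$ an initial piece of the walk from that vertex is within $\rho/1000$ of the segment.

By Lemma \ref{L:IP} and compactness, any fixed disc whose double lies in $\HH$ is regular for small $\delta$, with a universal constant. Under (CR), concatenating rectangles shows that all discs of radius at least $Cr_\delta$ in a given compact subset of $\HH$ are regular, with a common constant.

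For a segment $\sigma$ and a width $t$, write $N^q=\{z\in\overline\HH:\dist(z,\sigma)<qt\}$. For $y\in V$, let $\Pi_y(w)$ be the probability that the walk from $w$ leaves $N^2$ at the vertex $y$ before being absorbed.

\begin{lemma}\label{L:harm}
Assume \textup{(IP)}.
\begin{enumerate}
\item[(a)] Let $N$ be open in $\overline\HH$ and let $S\subset N$ be compact. For every $\eta>0$ there is $\eps>0$ such that the following holds for small $\delta$. If $u$ is harmonic in $N$ and $u(\dagger)=0$, then $|u(x)-u(y)|\le\eta\|u\|_N$ for all $x,y\in S$ with $|x-y|<\eps$. Bounded sequences of such functions have locally uniform subsequential limits, which are harmonic and vanish on $\R$.
\item[(b)] Let $\sigma$ be a fixed cut and $t$ a fixed width. Then, for small $\delta$,
\begin{equation}\label{E:harnack}
\sum_y\|\Pi_y\|_{N^1}\le C .
\end{equation}
The same bound holds uniformly for segments of length $100t$ such that $N^4\subset\HH$ and all discs of radius $t$ centred in $N^2$ are regular.
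\end{enumerate}
\end{lemma}

\begin{proof}
(a) Away from $\R$, the walk from $x$ is very likely to close a circuit around $y$ inside $N$, and so to hit each of the two paths from $y$ given by (P). Near $\R$, it is very likely to be absorbed before leaving $N$. This gives the continuity estimate. By Lemma \ref{L:IP}, any limit has the mean value property.

(b) We claim that there is a vertex $w_0$ from which the walk has probability at least $c$ of hitting, before it leaves $N^2$, any given path in $V$ that crosses $N^2\setminus N^1$. In the second case, it suffices to close a circuit in $N^2\setminus N^1$. In the first, take $w_0$ near the middle of the arc $\HH\cap\partial N^{3/2}$. With probability at least $c$ the walk follows this arc to the left until it is absorbed, and likewise to the right. The path meets the union of any left and any right trajectory. So it meets all the left ones or all the right ones, which proves the claim.

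By (P), $\|\Pi_y\|_{N^1}\le C\,\Pi_y(w_0)$. Now sum over $y$.
\end{proof}

\section{Convergence of correlation functions}\label{S:corr}

\subsection{Cumulants as traces}

A \emph{form} is an antisymmetric function $\omega$ on oriented edges. Define
\[
K\omega(x)=\sum_{e^-=x}p(e)\omega(e)\quad(x\in V),\qquad
K\omega(f)=\sum_{e\in\partial f}\omega(e)\quad(f\ne f_0),
\]
with $\partial f$ oriented anticlockwise. The signs multiply to $-1$ around each quadrilateral, so $K$ is a Kasteleyn matrix for $\cG$.

Multiply the term of each half-edge by $\exp(\sum_j\lambda_js_{a_j})$. By Kasteleyn's theorem and \eqref{E:KPW}, the logarithm of the new determinant is $\log\E\exp(\sum_j\lambda_jH(a_j))$, up to an affine function of $\lambda$. Let $\dot K_a$ be obtained from $K$ by multiplying each term by $s_a$, and let $A_a=K^{-1}\dot K_a$. If no edge of $\cG$ meets two of the cuts, differentiating gives the joint cumulant
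\begin{equation}\label{E:cum}
\kappa\big(H(a_1),\dots,H(a_k)\big)=(-1)^{k-1}\sum\tr\big(A_{a_{j_1}}\cdots A_{a_{j_k}}\big),\qquad k\ge2,
\end{equation}
where the sum is over the $(k-1)!$ cyclic orders of $\{1,\dots,k\}$.

For any function $u$ on $V\cup\{\dagger\}$, put $\bar u=u-u(v_a)$ and
\[
R_au(w)=\E_w\sum_n\zeta_a(e_n)\,\bar u(e_n^+),\qquad R_au(\dagger)=0 .
\]
The sum runs until the walk is absorbed.

\begin{lemma}\label{L:R}
We have $A_a\,du=\alpha_u-dR_au$, where
\[
\alpha_u(e)=s_a(e^+,e)\,\bar u(e^+)-s_a(e^-,e)\,\bar u(e^-).
\]
\end{lemma}

\begin{proof}
Let $f\ne f_0$. At a corner $(x,f)$, let $e$ and $e'$ be the edges of $\partial f$ entering and leaving $x$. Summation by parts gives
\[
(\dot K_adu-K\alpha_u)(f)=\sum_{(x,f)}\bar u(x)\big[s_a(f,e)-s_a(x,e)+s_a(x,e')-s_a(f,e')\big].
\]
The bracket is the winding number of the quadrilateral around $a$. It vanishes unless $x=v_a$, and in that case $\bar u(x)=0$. So the sum is zero, as is $K\,dR_au(f)$.

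At $x\in V$, the identity $\zeta_a(e)=s_a(e^-,e)-s_a(e^+,e)$ and the Markov property give
\[
(\dot K_adu-K\alpha_u)(x)=\sum_{e^-=x}p(e)\zeta_a(e)\bar u(e^+)=-K\,dR_au(x).\qedhere
\]
\end{proof}

\begin{proof}[Proof of \eqref{E:KPW}]
The face rows of $K$ and $\dot K_a$ do not depend on $p$. Those of $K$ define a surjective map whose kernel is the space of exact forms. So $du\mapsto\alpha_u$ extends to a linear map $\Lambda$ on all forms, independent of $p$, such that $K\Lambda=\dot K_a$ on the face rows.

Now let $p$ be the indicator of a single tree. The determinant then has one term, so $\tr A_a=\sum_Ms_a$. The map $A_a-\Lambda$ takes values in the exact forms, so its trace is that of $-R_a$ on functions vanishing at $\dagger$. As the walk follows the tree, the only diagonal entry of $R_a$ that can be nonzero is the one at $v_a$, which equals $-H(a)$. Hence $\sum_Ms_a=\tr\Lambda+H(a)$.
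\end{proof}

\subsection{An estimate at the tip of the cut}

If $u$ is harmonic at the vertices visited before a stopping time $\tau$, then for any function $\beta$,
\begin{equation}\label{E:gauge}
\E_w\sum_{n<\tau}d\beta(e_n)\,u(e_n^+)=\E_w(\beta u)(X_\tau)-(\beta u)(w).
\end{equation}
Near a point of the cut other than the tip we have $\zeta_a=d\beta$, where $-\beta$ is the indicator of the left side and $\beta(\dagger)=0$. So \eqref{E:gauge} controls the sum there. The next lemma, which is the key to Theorem \ref{T:corr}, treats the tip. It assumes nothing about the graph at scales much smaller than $\rho$.

\begin{lemma}\label{L:tip}
Let $B(a,4\rho)$ be regular, let $u$ be harmonic in it with $u(v_a)=0$, and let $\tau$ be the exit time of $B(a,2\rho)$. For every vertex $w$ with $\rho/2\le|w-a|\le\rho$,
\[
\Big|\E_w\sum_{n<\tau}\zeta_a(e_n)\,u(e_n^+)\Big|\le C\|u\|_{B(a,4\rho)},
\]
where $C$ depends only on the regularity constant.
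\end{lemma}

\begin{proof}
Normalise so that $\|u\|_{B(a,4\rho)}=1$.

\emph{Step 1: a nodal cut.} Let $\Gamma$ be the union of the edges contained in $B(a,4\rho)$ for which $u(e^-)u(e^+)>0$. No cycle of $\Gamma$ surrounds $a$. Indeed, such a cycle would avoid $v_a$ and hence surround it, and the maximum principle would give $u(v_a)\ne0$.

By planar duality there is a simple arc $\sigma'$ from $a$ to $\partial B(a,3\rho)$ which avoids $\Gamma$ and the vertices, and crosses each edge at most once. We stop it on first reaching this circle. On $\overline B(a,3\rho)\setminus\sigma'$ there is a continuous determination $\theta'$ of $\arg(z-a)$. Its values on the circle fill an interval of length $2\pi$, so we may assume that $|\theta'|\le2\pi$ there.

Let $\theta$ be a determination which jumps on the original cut, with $|\theta|\le2\pi$, and put $\beta=(\theta'-\theta)/2\pi$. On the edges inside $B(a,3\rho)$,
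\[
\zeta_a=\zeta'+d\beta,
\]
where $\zeta'$ is the crossing number with $\sigma'$. In particular $|\zeta'(e)|\le\mathbf 1\{u(e^-)u(e^+)\le0\}$.

\emph{Step 2: the local time.} At a vertex $x\in B(a,2\rho)$, harmonicity gives
\[
\sum_{e^-=x}p(e)\,|\zeta'(e)u(e^+)|\le\sum_{e^-=x}p(e)\,|u(e^+)|-|u(x)| .
\]
This is clear if $u(x)=0$. If $u(x)>0$, the right side equals $2\sum p(e)\max(-u(e^+),0)$, and the case $u(x)<0$ is symmetric. Summing along the walk, the contribution of $\zeta'$ is at most $\E_w|u(X_\tau)|\le1$. By \eqref{E:gauge}, it remains to show that
\begin{equation}\label{E:betau}
|\beta(x)u(x)|\le C\qquad\text{for }\rho/2\le|x-a|<3\rho .
\end{equation}

\emph{Step 3: proof of \eqref{E:betau}.} Suppose that $u(x)>0$. Let $E$ be the event that the walk from $x$ sees only positive values of $u$, up to and including its exit from $B(a,3\rho)$. By optional stopping, $u(x)\le\P_x(E)$. On $E$ the walk stays in $\Gamma$ and so avoids $\sigma'$. If $W$ is its winding around $a$ until it meets $\partial B(a,3\rho)$, it follows that $|\beta(x)|\le2+|W|/2\pi$ on $E$.

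Cut the walk into pieces, each ending when the walk has moved by $\rho/10$. Let $\mathsf n$ be the number of pieces up to the exit. By regularity $\mathsf n$ has a geometric tail, and each piece has diameter less than $\rho/4$.

Call an excursion inside $B(a,\rho/2)$ deep if it reaches $B(a,\rho/4)$. There are at most $\mathsf n$ deep excursions. On $E$, each of them joins two points of $\partial B(a,\rho/2)$ within this disc, slit along an initial part of $\sigma'$. So it winds by at most $2\pi$. The rest of the walk consists of at most $2\mathsf n$ arcs of diameter less than $\rho/4$ lying outside $B(a,\rho/4)$, and each winds by at most $\pi$. Thus $|W|\le4\pi\mathsf n$ on $E$, and
\[
|\beta(x)|\,u(x)\le|\beta(x)|\,\P_x(E)\le\E_x[2+2\mathsf n]\le C.\qedhere
\]
\end{proof}

\paragraph{Decomposition into stages.}
The local estimates are combined as follows. Cover the cut by $B(a,\rho)$ and by discs of radius $\rho/10$ centred on the cut outside $B(a,\rho)$. Start the walk outside $B(a,\rho/2)$. A \emph{stage} begins when the walk is in one of these discs and no stage is in progress. It ends when the walk leaves the double of that disc or is absorbed.

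No stage begins in $B(a,\rho/2)$. Hence, if $u$ is harmonic near the cut, \eqref{E:gauge} and Lemma \ref{L:tip} bound the conditional expectation of the contribution of each stage to $R_au$ by $C\sup|\bar u|$. Outside the stages, $\zeta_a(e_n)$ vanishes except possibly on the final boundary edge. Therefore
\begin{equation}\label{E:stages}
|R_au(w)|\le C\sup|\bar u|\,\big(1+\E_w[\text{number of stages}]\big).
\end{equation}

\subsection{Proof of Theorem \ref{T:corr}}

By \eqref{E:hH} and compactness, it suffices to prove the following.

\begin{prop}\label{P:cum}
Assume \textup{(IP)} and let $a_j^\delta\to a_j$, where $a_1,\dots,a_k\in\HH$ are distinct. The joint cumulant of $H(a_1^\delta),\dots,H(a_k^\delta)$ tends to $\frac1{2\pi^2}\log\big|\frac{a_1-\bar a_2}{a_1-a_2}\big|$ if $k=2$, and to $0$ if $k\ge3$.
\end{prop}

Take parallel cuts in a direction for which the limiting cuts $\sigma_j$ are disjoint. Choose the width $t$ so that their neighbourhoods $N_j^4$ are disjoint. We abbreviate $A_{a_j^\delta}$ to $A_j$, and similarly for $R_j$ and $\zeta_j$.

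For $i\ne j$, all boundary edges issuing from $N_i^3$ have the same value $\iota\in\{0,1\}$ of $\zeta_j$. Define $R_{ij}u=R_ju-\iota\,\bar u(\dagger)$ on $V$, and $R_{ij}u(\dagger)=0$. This function is harmonic in $N_i^3$, and Lemma \ref{L:R} gives
\begin{equation}\label{E:Rij}
A_j\,du=-dR_{ij}u\qquad\text{on the edges issuing from }N_i^3 .
\end{equation}
A harmonic function in the continuum which is constant on a real interval is extended across that interval by reflection.

\begin{lemma}\label{L:cauchy}
For small $\delta$, every $u$ harmonic in $N_j^1$ with $u(\dagger)=0$ satisfies $\|R_{ij}u\|_{N_i^3}\le C\|u\|_{N_j^1}$. If such functions $u^\delta$ converge uniformly to $u$, then $R_{ij}u^\delta$ converges uniformly on $N_i^3$ to the harmonic function which vanishes on $\R$ and whose $\partial_z$-derivative is
\begin{equation}\label{E:cauchy}
\frac1{2\pi i}\int_{\bar a_j}^{a_j}\frac{\partial_zu(y)}{y-z}\,dy .
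\end{equation}
The integral runs along $\sigma_j$ and its reflection.
\end{lemma}

\begin{proof}
Apply \eqref{E:stages} with a fixed small $\rho$. By Lemma \ref{L:IP}, at the start of each stage the walk has probability at least $c$ of being absorbed within a bounded number of stages. So the expected number of stages is bounded, which proves the first claim.

Write $a=a_j$ and $g^\delta=R_ju^\delta$. Let $m(\rho)$ be the supremum of $|g^\delta|$ outside $B(a^\delta,\rho)$. For each fixed small $\rho$ and all small $\delta$, Lemma \ref{L:tip} and the Markov property give
\[
m(\rho/2)\le m(\rho)+C\|\bar u^\delta\|_{B(a^\delta,4\rho)},
\]
with a universal $C$. The limit of the last term is $O(\rho)$, which is summable over dyadic $\rho$. Thus $\limsup_\delta m(\rho)$ is bounded uniformly in $\rho$.

The function $g^\delta$ is harmonic away from the cut and from $\R$. Near any point of the cut other than the tip, $g^\delta-\mathbf 1_{\rm left}\bar u^\delta$ is harmonic and vanishes at $\dagger$, by \eqref{E:gauge}. By Lemma \ref{L:harm}(a), $g^\delta$ has subsequential limits $g$ with the following properties, where $\bar u=u-u(a)$:
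\begin{itemize}
\item $g$ is bounded and harmonic in $\HH\setminus\sigma_j$;
\item on $\R$, it equals $0$ to the right of the cut and $-u(a)$ to the left;
\item $g-\mathbf 1_{\rm left}\bar u$ extends harmonically across $\sigma_j\setminus\{a\}$.
\end{itemize}
Near $a$, write $\bar u=2\Re F$ with $F$ holomorphic and $F(a)=0$. The function $2\Re\big(\frac1{2\pi i}F(z)\log(z-a)\big)$ is bounded and has the same jump as $g$. Their difference has a removable singularity, so $\partial_zg=O(|\log|z-a||)$.

After reflection, $\partial_zg$ is holomorphic off the doubled cut, jumps by $\partial_zu$ across it, and tends to $0$ at infinity. By the Plemelj formula and Liouville's theorem it equals \eqref{E:cauchy}. This determines $g$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:cum}]
A form $\omega$ in the image of $A_2$ satisfies $K\omega=0$ throughout $N_1^4$. So near $\sigma_1$ it is the differential of a harmonic function vanishing at $\dagger$. This function is unique on $N_1^2$, because the vertices of $N_1^2$ are connected to $\dagger$ within $N_1^3$. Since $A_1\omega$ depends only on the values of $\omega$ near $\sigma_1$, cyclicity of the trace and \eqref{E:Rij} give
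\[
\tr(A_2\cdots A_kA_1)=(-1)^k\tr\mathsf T,\qquad\mathsf T=R_{12}R_{23}\cdots R_{k1}.
\]
Here $\mathsf T$ acts on the functions that are harmonic in $N_1^2$ and vanish at $\dagger$. In the basis $(\Pi_y)$ of this space, $\tr\mathsf T=\sum_y(\mathsf T\Pi_y)(y)$. By Lemma \ref{L:cauchy} and \eqref{E:harnack}, we have $\sum_y\|\mathsf T\Pi_y\|_{N_1^3}\le C$.

Fix $\eta>0$. Take a finite continuous partition of unity $(\chi_l)$ near the closure of $\HH\cap\partial N_1^2$, and a point $x_l\in\HH$ in the support of each $\chi_l$. Let $\Pi\chi=\sum_y\chi(y)\Pi_y$. If the supports are small enough, Lemma \ref{L:harm}(a) gives, for small $\delta$,
\begin{equation}\label{E:finite}
\Big|\tr\mathsf T-\sum_l(\mathsf T\Pi\chi_l)(x_l)\Big|\le\eta ,
\end{equation}
where functions are evaluated at a vertex nearest to $x_l$.

By Lemma \ref{L:IP}, $\Pi\chi_l$ converges uniformly on $N_1^1$ to the harmonic extension $\Pi^0\chi_l$ which vanishes on $\R$. Put
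\[
\mathsf k(z,y_1)=\frac1{(2\pi i)^k}\int\frac{dy_2\cdots dy_k}{(y_2-z)(y_3-y_2)\cdots(y_1-y_k)},\qquad
\phi_y(x)=\int_{\bar x}^x\mathsf k(z,y)\,dz ,
\]
where $y_j$ runs from $\bar a_j$ to $a_j$. The function $\phi_y$ is harmonic in $N_1^3$, vanishes on $\R$, and satisfies $\partial_z\phi_y=\mathsf k(\cdot,y)$. By $k$ applications of Lemma \ref{L:cauchy}, the sum in \eqref{E:finite} converges to
\[
\int_{\bar a_1}^{a_1}\partial_z\Pi^0\Big(\sum_l\phi_y(x_l)\chi_l\Big)(y)\,dy .
\]
As the partition is refined, this tends to $\int\mathsf k(y,y)\,dy$. By \eqref{E:cum}, the cumulant therefore converges to
\[
-\frac1{(2\pi i)^k}\int\sum_\varpi\prod_{j=1}^k\frac{dy_j}{y_{\varpi(j)}-y_j},
\]
where $\varpi$ ranges over the cyclic permutations of length $k$.

These are the integrals of \cite{Ken}. For $k=2$ we obtain
\[
-\frac1{4\pi^2}\int_{\bar a_1}^{a_1}\!\int_{\bar a_2}^{a_2}\frac{dy_1\,dy_2}{(y_1-y_2)^2}=\frac1{2\pi^2}\log\Big|\frac{a_1-\bar a_2}{a_1-a_2}\Big| .
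\]
For $k\ge3$ the integrand is zero. Indeed, as a function of $y_1$ it vanishes at infinity and has at most simple poles. In its residue at $y_j$, the cycles in which $1$ immediately precedes $j$ cancel those in which $1$ immediately follows $j$.
\end{proof}

\section{Scaling limits of the winding field}\label{S:field}

\subsection{A zero-free region for planar dimers}

The next result holds for every planar bipartite dimer model. It is in the spirit of the restrictions on the zeros of characteristic polynomials found in \cite{KOS}. The flow used in its proof is of the type that defines Coulomb gauges in \cite{KLRR}.

\begin{prop}\label{P:LY}
Let $H$ be the height function of the dimer model on a finite bipartite graph embedded in the sphere, with nonnegative weights. Let $\nu$ be a complex function on the faces with $\sum_F\nu(F)=0$ and $\sum_F|\Im\nu(F)|<2\pi$. Then $\E\exp\big(\sum_F\nu(F)H(F)\big)\ne0$.
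\end{prop}

\begin{proof}
Delete the edges of weight zero. Up to a nonzero factor, the expectation is a dimer partition function $Z$ with complex edge weights. The alternating product of these weights along a cycle has argument $\pm\sum\Im\nu(F)$, where the sum is over the faces on one side of the cycle.

Suppose that $Z=0$. Among the subgraphs which have a perfect matching and whose partition function vanishes, take one that is minimal for inclusion. It is connected, it is not a single edge, and each of its edges lies in a perfect matching. Hence it has no cut vertex, and its faces are bounded by cycles. For a face $F$ of this subgraph, let $\theta_F$ be the total of $\Im\nu$ over the original faces that it contains. Then $\sum|\theta_F|<2\pi$.

For an edge $e=bw$, let $\omega(e)$ be the total weight of the matchings containing $e$. By minimality $\omega(e)\ne0$. The values of $\omega$ around any vertex add up to the partition function, which is zero.

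A Kasteleyn matrix of the subgraph is singular, so its adjugate has rank at most one. Therefore $\omega(e)$ is the signed weight of $e$, multiplied by a function of $b$ and a function of $w$. If $e_1,\dots,e_{2n}$ bound a face $F$, the Kasteleyn sign $(-1)^{n+1}$ gives
\begin{equation}\label{E:face}
\prod_{i=1}^n\Big(-\frac{\omega(e_{2i-1})}{\omega(e_{2i})}\Big)\in-e^{\pm i\theta_F}\R_+ .
\end{equation}
To the corner between consecutive edges $e,e'$, assign the angle $\vartheta=|\Arg(-\omega(e)/\omega(e'))|\in[0,\pi]$. By \eqref{E:face}, the angles at the black corners of $F$ add up to at least $\pi-|\theta_F|$, and so do those at the white corners.

Around a vertex, $\sum(\pi-\vartheta)\ge2\pi$. Otherwise the arguments of the $\omega(e)$ would lie on a closed curve of length less than $2\pi$ in the unit circle, hence in an open half circle, and the $\omega(e)$ could not add up to zero.

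Let $n_0,n_1,n_2$ be the numbers of vertices, edges and faces. Summing over faces and over vertices, and using Euler's formula,
\[
2\pi n_2-2\sum_F|\theta_F|\le\sum\vartheta\le2\pi(n_1-n_0)=2\pi n_2-4\pi .
\]
This contradicts $\sum|\theta_F|<2\pi$.
\end{proof}

The passage from a zero-free region to cumulant bounds is due to Michelen and Sahasrabudhe \cite{MS}. We use the reflection argument of Eremenko and Fryntov \cite{EF}.

\begin{corollary}\label{C:cum}
Let $Y=\sum_a\nu(a)H(a)$ with $\nu$ real, and let $\|\nu\|=\sum_a|\nu(a)|$. The cumulants of $Y$ satisfy
\[
|\kappa_m(Y)|\le m!\,\|\nu\|^{m-2}\Var Y\qquad(m\ge2).
\]
Moreover, each difference $H(a)-H(b)$ has the law of a constant plus a sum of independent Bernoulli variables.
\end{corollary}

\begin{proof}
Assume that $\|\nu\|=1$, and put the mass $-\sum\nu$ on the outer face. By Proposition \ref{P:LY}, $\Psi(z)=\log\E e^{zY}$ is holomorphic for $|\Im z|<\pi$.

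For $0<y_0<\pi/2$, consider the harmonic function $\Re\Psi(x+iy)-\Re\Psi(x+i(2y_0-y))$ on the strip $0\le y\le y_0$. It is nonnegative for $y=0$ and zero for $y=y_0$. It tends to zero at infinity, since $Y$ takes finitely many values. So it is nonnegative, and $\Im\Psi'=-\partial_y\Re\Psi\ge0$ on the line $y=y_0$. Now
\[
\frac{\kappa_m(Y)}{(m-1)!}=\frac2\pi\int_0^\pi\Im\Psi'(e^{it})\sin((m-1)t)\,dt ,
\]
and $|\sin((m-1)t)|\le(m-1)\sin t$. This proves the bound.

For the last claim, Proposition \ref{P:LY} shows that the zeros of the Laurent polynomial $\E\,t^{H(a)-H(b)}$ in $\mathbb C\setminus\{0\}$ are real and negative.
\end{proof}

\subsection{Proof of Theorem \ref{T:field}}

By \eqref{E:hH}, Corollary \ref{C:cum} applies to $(\bar h,\psi)$ with $\|\nu\|\le2\pi\|\psi\|_{L^1}$.

\paragraph{Tightness.}
If $(\bar h,\psi)$ has variance $s^2$, its fourth moment is at most $3s^4+Cs^2$. By the Paley--Zygmund inequality, tightness forces $s$ to be bounded. Taking $\psi\ge\mathbf 1_S$ and using $C^\delta\ge0$, we see that $\iint_{S\times S}C^\delta$ is then bounded.

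From now on assume this bound for all compact $S$. For $\psi\in C_c^\infty(D)$, the Fourier transform of $\psi\bar h$ has bounded second moment, uniformly in the frequency. So $\E\|\psi\bar h\|^2_{H^{-1-\eta}}$ is bounded for every $\eta>0$, and tightness follows from Rellich's theorem.

\paragraph{The covariance.}
Along a subsequence, the positive measures $C^\delta(z,w)\,dz\,dw$ converge vaguely. By Theorem \ref{T:corr}, the limit is $2G_D(z,w)\,dz\,dw$ plus a positive measure $\Sigma$ on the diagonal. Condition \eqref{E:U} says exactly that these measures are locally bounded and that $\Sigma=0$ for every such subsequence. So both parts of the theorem follow by the method of moments, once we show that
\begin{equation}\label{E:goal}
\kappa_m\big((\bar h,\psi)\big)\to0\qquad\text{for all }m\ge3\text{ and }\psi\in C_c^\infty(D).
\end{equation}

\paragraph{Higher cumulants.}
Fix $0<\eps\ll\ell$ and cover the support $S$ of $\psi$ by grid squares $Q$ of side $\eps$. Write $Q\sim Q'$ if the closures of $Q$ and $Q'$ meet. Let $Y_Q=(\bar h,\psi\mathbf 1_Q)$ and $s_Q^2=\Var Y_Q$. Since $C^\delta\ge0$, we have $\sum_Qs_Q^2\le C$. By Corollary \ref{C:cum} and polarisation,
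\begin{equation}\label{E:polar}
|\kappa(Y_{Q_1},\dots,Y_{Q_m})|\le C\eps^{2(m-2)}\sum_js_{Q_j}^2 .
\end{equation}

Expand the cumulant in \eqref{E:goal} as a sum over tuples $(Q_1,\dots,Q_m)$. Tuples with no pair $Q_i\sim Q_j$ contribute $o(1)$ as $\delta\to0$, by Theorem \ref{T:corr}. Next consider tuples with one such pair, and with a different pair of indices whose squares are within distance $2\ell$. A given square occurs in at most $C\ell^2\eps^{-2(m-2)}$ of them. By \eqref{E:polar}, their terms add up to $O(\ell^2)$ in absolute value. It follows that
\begin{equation}\label{E:main}
\kappa_m\big((\bar h,\psi)\big)=\binom m2\sum_{Q\sim Q'}\kappa(Y_Q,Y_{Q'},Z_Q,\dots,Z_Q)+O(\ell^2)+o(1),
\end{equation}
where $Z_Q$ is the sum of $Y_{Q''}$ over the squares $Q''$ at distance more than $\ell$ from $Q$.

For $Q\sim Q'$ put $t^2=s_Q^2+s_{Q'}^2+\eps^2$, so that $\sum_{Q\sim Q'}t^2\le C$. By Corollary \ref{C:cum}, all moments of $Y_Q/t$, $Y_{Q'}/t$ and $Z_Q$ are uniformly bounded.

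We now use an observation of Newman \cite{New}. If $\tilde U\pm U$ and $\tilde W\pm W$ are increasing functions of the heights, then the FKG inequality implies $|\Cov(U,W)|\le\Cov(\tilde U,\tilde W)$. Take $U=F_1(Y_Q/t,Y_{Q'}/t)$ and $W=F_2(Z_Q)$, where $F_1$ and $F_2$ are $1$-Lipschitz. We can take for $\tilde U$ the integral of $Ct^{-1}h$ over $Q\cup Q'$, and for $\tilde W$ the integral of $Ch$ over the squares that make up $Z_Q$. By Theorem \ref{T:corr}, for small $\delta$,
\[
|\Cov(U,W)|\le C_\ell\,\eps^2/t\le C_\ell\,\eps .
\]
Truncating polynomials, we deduce that the mixed moments of $(Y_Q/t,Y_{Q'}/t)$ and $Z_Q$ factorise, up to an error that tends to zero with $\eps$ uniformly in $Q,Q'$. So each cumulant on the right of \eqref{E:main} is $t^2$ times a uniformly small quantity. Letting $\delta\to0$, then $\eps\to0$, and then $\ell\to0$ proves \eqref{E:goal}.\qed

\section{Crossing estimates above a mesoscopic scale}\label{S:third}

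\subsection{A bound on the covariance}

\begin{prop}\label{P:log}
Assume \textup{(IP)} and \textup{(CR)}, and let $S\subset\HH$ be compact. For small $\delta$ and all $a,b\in S$ with $r:=|a-b|\ge Cr_\delta$,
\[
\Cov(H(a),H(b))\le C\big(1+|\log r|^7\big).
\]
\end{prop}

One difficulty is that (CR) allows the walk to drift towards $a$, so that it may return to scale $r$ polynomially many times. The proof shows that such a drift makes harmonic functions flatter by the same factor.

\begin{proof}
By Proposition \ref{P:cum} we may assume that $r$ is small.

\emph{Step 1: the cuts.} Suppose that $\Re a\le\Re b$. Draw the cut from $a$ in direction $e^{-3i\pi/4}$, and the cut from $b$ in direction $e^{-i\pi/4}$. Points of these cuts at distances $x$ and $y$ from their tips are at least $(r+x+y)/4$ apart.

Let $a_l$ and $b_l$ be the points at distance $(2^l-1)r$ from the tips, for $0\le l\le m$. Here $m$ is the largest integer with $2^mr\le\dist(S,\R)/1000$. After moving $a$ and $b$ slightly within their quadrilaterals, all these points are interior to quadrilaterals. By Proposition \ref{P:cum},
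\[
\Cov(H(a),H(b))=\sum_{i,j<m}\Cov\big(H(a_i)-H(a_{i+1}),\,H(b_j)-H(b_{j+1})\big)+O(1).
\]
We show that each term is $O(m^5)$. The estimates below apply equally to both cuts, so assume that $i\le j$.

Let $N_l^q$ and $\tilde N_l^q$ be the neighbourhoods of $[a_l,a_{l+1}]$ and $[b_l,b_{l+1}]$ with width $t=2^lr/100$. For $q\le4$, those around one cut are disjoint from the other cut and from its neighbourhoods. Put $M=m+5$, let $B_l=B(a,2^lr)$ for $l\le M$, and let $B_{M+1}=\HH$. The neighbourhoods of index $l$ lie in $B_{l+2}$, and they lie outside $B_{l-1}$ if $l\ge3$.

Put $R=R_{a_i}-R_{a_{i+1}}$ and $\tilde R=R_{b_j}-R_{b_{j+1}}$. The function $s_{a_i}-s_{a_{i+1}}$ is supported near $[a_i,a_{i+1}]$. Beyond $a_{i+1}$, the summand defining $Ru$ is $\zeta_{a_i}(e_n)$ times the constant $u(v_{a_{i+1}})-u(v_{a_i})$. So $Ru$ depends only on the restriction of $u$ to $N_i^1$, modulo constants.

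Exactly as in the proof of Proposition \ref{P:cum}, our covariance equals $-\tr(\tilde RR)$. The trace is now taken on functions harmonic in $N_i^2$, modulo constants. Using the basis $(\Pi_y)$ and \eqref{E:harnack}, it suffices to prove that
\begin{equation}\label{E:RR}
\osc_{N_i^3}(\tilde RRu)\le Cm^5\osc_{N_i^1}u\qquad\text{for }u\text{ harmonic in }N_i^1 .
\end{equation}

\emph{Step 2: excursions.} An $l$-excursion starts when the walk is in $B_l$ and lasts until it next leaves $B_{l+1}$; successive $l$-excursions are disjoint in time. For $i<k\le M+1$, let $T_{ik}$ be the expected total number of $l$-excursions with $i\le l<k$ started before the exit from $B_k$, maximised over the starting vertex. Put $T_{ik}=1$ for $k\le i$.

By regularity, and by Lemma \ref{L:IP} at the top scale, $T_{i,i+2}\le C$. For $l\le j$, each $l$-excursion is contained in a $j$-excursion. Hence $T_{ik}\le T_{i,j+1}T_{jk}$ for $i\le j<k$. Taking $j=i+1$ or $j=k-2$, and using monotonicity, we see that changing an index by one changes $T_{ik}$ by a bounded factor. Thus
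\begin{equation}\label{E:sub}
T_{ik}\le C\,T_{ij}T_{jk}\qquad(i\le j\le k).
\end{equation}

We claim also that if $u$ is harmonic in $B_k$ and $i<k\le M$, then
\begin{equation}\label{E:flat}
\osc_{B_i}u\le\frac{Cm}{T_{ik}}\osc_{B_k}u .
\end{equation}
Let $[u_-,u_+]$ be the range of $u$ on $B_i$. By (P), there is a path from $B_i$ to the outside of $B_k$ on which $u\le u_-$, and another on which $u\ge u_+$. Each $l$-excursion closes a circuit in $B_{l+1}\setminus B_l$ with conditional probability at least $c$. When it does, the martingale $u(X)$ crosses $[u_-,u_+]$. By Doob's upcrossing inequality, the expected number of $l$-excursions is at most $C\osc_{B_k}u/(u_+-u_-)$. Summing over $l$ gives \eqref{E:flat}.

\emph{Step 3: a bound on $R$.} Let $\osc_{N_i^1}u\le1$. Let $g_k(w)$ be the expectation of the sum defining $Ru(w)$, stopped on leaving $B_k$. We claim that
\begin{equation}\label{E:gk}
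|g_k(w)|\le CT_{ik}\qquad\text{for }k\ge i+3\text{ and }w\notin N_i^1 .
\end{equation}
Use the decomposition into stages, with discs of radius $2^ir/10^3$ at the two tips $a_i$ and $a_{i+1}$. Cover the rest of each $[a_l,a_{l+1}]$, for $i\le l<m$, by boundedly many discs of radius $2^lr/10^4$. Cover the remainder of the cut by boundedly many discs of radius $2^mr/10^4$.

Each stage contributes $O(1)$. This remains true for a stage interrupted by the exit from $B_k$, by \eqref{E:gauge}, since stages at the tips are never interrupted. A stage of scale $l$ begins during an $(l+2)$-excursion, and by regularity each such excursion contains a bounded expected number of them. Only scales $l\le k+1$ occur before the exit from $B_k$. Finally, the expected number of stages on the remainder of the cut is bounded, by Lemma \ref{L:IP}. This proves \eqref{E:gk}.

For $j+3\le k\le M$, the function $g_{k+1}-g_k$ is harmonic in $B_k$ and is bounded there by $CT_{ik}$. By \eqref{E:flat} and \eqref{E:sub}, its oscillation on $B_{j+2}$ is at most $CmT_{ik}/T_{jk}\le CmT_{ij}$. Summing over $k$, and applying \eqref{E:gk} to $g_{j+3}$, we get
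\begin{equation}\label{E:out}
\osc_{B_{j+2}\setminus N_i^2}(Ru)\le Cm^2\,T_{ij}\osc_{N_i^1}u .
\end{equation}
In particular this bounds the oscillation of $Ru$ on $\tilde N_j^1$.

\emph{Step 4: a bound on $\tilde R$.} Let $\tilde u$ be harmonic in $\tilde N_j^1$ with oscillation at most one. The analogue of \eqref{E:out} with equal indices bounds the oscillation of $\tilde R\tilde u$ on $B_{j+2}\setminus\tilde N_j^2$ by $Cm^2$. If $j\ge i+5$, then $\tilde R\tilde u$ is harmonic in $B_{j-1}$ and we can apply \eqref{E:flat}. If $j<i+5$, then $T_{ij}\le C$. In both cases
\[
\osc_{N_i^3}(\tilde R\tilde u)\le Cm^3/T_{ij}.
\]
Together with \eqref{E:out}, this gives \eqref{E:RR}.
\end{proof}

\subsection{Proof of Theorem \ref{T:third}(i)}

Given $a$ in a compact set, choose $b$ at distance $Cr_\delta$ from it, and join them by a straight segment in $D$. Consecutive faces along this segment share a vertex, and at most $CL_\delta$ distinct vertices occur in this way. After erasing loops, we obtain a chain of at most $CL_\delta$ quadrilaterals from $a$ to $b$ in which neighbours share a black vertex. By (H1), $H(a)-H(b)$ ranges over an interval of length at most $CL_\delta$.

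By Corollary \ref{C:cum} this difference is a shifted sum of independent Bernoulli variables, so its variance is also at most $CL_\delta$. With Proposition \ref{P:log},
\[
\Var H(a)\le\Var\big(H(a)-H(b)\big)+2\Cov(H(a),H(b))\le C\big(L_\delta+|\log r_\delta|^7\big).
\]
Use this bound and Cauchy--Schwarz for $|z-w|\le Cr_\delta$, and Proposition \ref{P:log} otherwise. For compact $S\subset D$ and small $\eps$, we obtain
\begin{equation}\label{E:diag}
\iint_{z,w\in S,\ |z-w|<\eps}C^\delta\le C\eps^2|\log\eps|^7+Cr_\delta^2\big(L_\delta+|\log r_\delta|^7\big).
\end{equation}
So \eqref{E:U} holds if $r_\delta^2L_\delta\to0$. For bounded density and edges of diameter $O(\delta)$ we have $L_\delta=O(1+r_\delta/\delta)$, which gives the last assertion.\qed

\subsection{Proof of Theorem \ref{T:third}(ii)}

Let $n=\lfloor r_\delta/(100\delta)\rfloor$. Tile $\Z^2$ by translates of the cell $[-n,n]^2$. In each cell keep only the following edges, and then scale by $\delta$:
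\begin{itemize}
\item the edges of the rings $\{\|x\|_\infty=k\}$, for $1\le k\le n$;
\item for $0\le k<n$, the edge from $((-1)^kk,0)$ to $((-1)^k(k+1),0)$.
\end{itemize}
The interior of each cell hangs from its boundary by a single edge. So the walk, observed at its successive visits to distinct cell corners, is a simple random walk on a square lattice of mesh $2n\delta$. It stays within distance $4n\delta$ of that walk. This gives (IP), and (CR) above the scale $100n\delta\le r_\delta$.

Each ring with $k<n$ is attached to the rest of the graph by two bridges, at opposite points. The spanning tree contains the bridges and omits one uniformly chosen edge of the ring, independently of everything else. All branches starting strictly inside the ring therefore follow its upper half, or all follow its lower half, according to an independent fair coin. The two outcomes differ in winding by $2\pi$.

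Let $Q$ be the central square of a cell, of side $n\delta$. On $Q$ the field $h$ is the sum of two independent terms. One of them is constant on $Q$, and equals $\pi$ times a sum of at least $n/2-3$ independent signs. Hence
\[
\iint_{Q\times Q}C^\delta\ge c\,n\,(n\delta)^4 .
\]
Summing over the cells in a closed square $S\subset D$, we find for small $\delta$ that
\[
\iint_{z,w\in S,\ |z-w|<r_\delta}C^\delta\ge c\,|S|\,n^3\delta^2\ge c'\,|S|\,r_\delta^3/\delta .
\]
All the assertions now follow from Theorem \ref{T:field}. For tightness when $r_\delta=\delta^{1/3}$, we also use \eqref{E:diag}.\qed

\section{Ergodic conductances}\label{S:erg}

\subsection{A variance bound for reversible weights}

Suppose that the weights are symmetric conductances $c(e)>0$. Let $\mathsf g$ be the inverse of the weighted Laplacian on $V$, with value zero at $\dagger$. Let $\mathsf g^*$ be the inverse of the dual Laplacian, with conductances $1/c(e)$ and value zero at $f_0$. Write $f_a$ for the face containing $a$. The next proof uses the block structure of $KK^*$, familiar from \cite{Ken,Dub}.

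\begin{lemma}\label{L:green}
For real $\nu$ supported on finitely many points outside $f_0$,
\[
\Var\sum_a\nu(a)H(a)\le\sum_{a,b}\nu(a)\nu(b)\,\mathsf g(v_a,v_b)\,\mathsf g^*(f_a,f_b).
\]
\end{lemma}

\begin{proof}
Rescale the rows and columns of $K$ so that its terms are $\pm c(e)^{1/2}$ on primal half-edges and $\pm c(e)^{-1/2}$ on dual ones. Multiply them by $\exp(i\theta\sum_a\nu(a)s_a)$ to obtain $K_\theta$. With $Y=\sum_a\nu(a)H(a)$,
\[
|\E e^{i\theta Y}|^2=\frac{\det K_\theta K_\theta^*}{\det K_0K_0^*},\qquad
K_\theta K_\theta^*=\begin{pmatrix}\Delta_\theta&B_\theta\\B_\theta^*&\Delta'_\theta\end{pmatrix}.
\]
The diagonal blocks are the two Laplacians, with a phase inserted on each edge. The entry $B_\theta(x,f)$ is a sum over the corners $(x,f)$. As in Lemma \ref{L:R}, each corner contributes $i\theta$ times the $\nu$-mass of its quadrilateral, up to $O(\theta^2)$.

The expansion $\log\det(I-P)=-\sum_n\tr(P^n)/n$ shows that inserting phases in a substochastic matrix $P$ cannot decrease $|\det(I-P)|$. Hence $\det\Delta_\theta\ge\det\Delta_0$ and $\det\Delta'_\theta\ge\det\Delta'_0$. Taking a Schur complement, we get
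\[
\log|\E e^{i\theta Y}|^2\ge-\tr(\mathsf gB_\theta\mathsf g^*B_\theta^*)+O(\theta^3).
\]
Comparing the terms of order $\theta^2$ proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{T:erg}}

For ergodic nearest neighbour conductances on $\Z^2$ with $\E[c+1/c]<\infty$, Biskup \cite[Section 4]{Bis} proved that, in almost every environment, the rescaled walk converges to a nondegenerate Brownian motion. Invariance under a quarter turn makes its covariance scalar, so (IP) holds. It remains to verify \eqref{E:U}. We work in $D$.

Let $\mu$ be the measure whose density on each lattice square is the sum of $c+1/c$ over its four sides. It dominates Lebesgue measure. By the ergodic theorem, almost surely $\mu(Q)\to C|Q|$ for every square $Q$.

Fix a compact $S\subset D$. Choose a connected finite union of squares $U$, with Lipschitz boundary, which contains a neighbourhood of $S$ and has closure in $D$. For small $\delta$ the vertices of $U$ lie in one component of the graph with $\dagger$ removed. The other components play no role, and we discard them.

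\paragraph{Step 1: freeing a boundary arc.}
The function $\mathsf g^*$ is too large, because it is grounded at a single face. We therefore change the boundary condition.

Fix a square $Q_0\subset U$. Prolong each lattice row meeting $Q_0$ in both directions, up to its first boundary edge. By planarity, the western ends lie in a set $I$ of consecutive boundary edges which contains none of the eastern ends. Move the marked point so that it is adjacent to $I$. Up to a constant, this changes each $H(a)$ by at most one.

Conditioning the tree to avoid $I$ gives the spanning tree of the network with $I$ deleted, in which all faces along $I$ are merged with $f_0$. In terms of dimers, the conditioning matches each edge of $I$ with a prescribed face. This amounts to prescribing the heights on the quadrilaterals adjacent to $I$. By (H1), each of these heights has at most two possible values, which are consecutive.

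Let $Y=\sum\nu(a)H(a)$ with $\nu\ge0$, and let $Y'$ have its conditional law. By Holley's inequality (H2), $Y$ lies stochastically between $Y'-\|\nu\|$ and $Y'+\|\nu\|$. Coupling by quantiles gives $\Var Y\le2\Var Y'+2\|\nu\|^2$.

From now on $\mathsf g$ and $\mathsf g^*$ refer to the network with $I$ deleted. Apply Lemma \ref{L:green} to each of the four types of corner in \eqref{E:hH}. For a small square $Q$ meeting $S$, with concentric double $2Q$, this gives
\[
\iint_{Q\times Q}C^\delta\le C|Q|^2+C\delta^4\sum_{x,y\in2Q}\mathsf g(x,y)^2+C\delta^4\sum_{f,f'\subset2Q}\mathsf g^*(f,f')^2 .
\]
We sum this over a cover of $S$ by overlapping squares of side $2\eps$. It then suffices to prove that
\begin{equation}\label{E:HS}
\lim_{\eps\to0}\limsup_{\delta\to0}\iint_{z,w\in U,\ |z-w|<\eps}\mathsf g(z,w)^2\,dz\,dw=0,
\end{equation}
and the same for $\mathsf g^*$. Here these nonnegative kernels are interpolated bilinearly in each variable.

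\paragraph{Step 2: eigenvalues.}
Equip the functions vanishing at $\dagger$ with the energy $\mathcal E(u)=\sum_ec(e)\,du(e)^2$. Let $J$ send $u$ to its bilinear interpolation, viewed in $L^2(U)$. Then $JJ^*$ has kernel $\mathsf g$.

Summing along the eastward rows bounds $\int_{Q_0}|u|$ by $C\delta\sum_e|du(e)|$. The embedding $W^{1,1}(U)\subset L^2(U)$ and Cauchy--Schwarz then give
\[
\|Ju\|\le C\delta\sum_e|du(e)|\le C\Big(\delta^2\sum_e1/c(e)\Big)^{1/2}\mathcal E(u)^{1/2}\le C\mathcal E(u)^{1/2}.
\]
For the dual network, use instead the faces just above the westward rows, which lead to $f_0$. The rest of the proof is the same for the two networks.

Spread the energy of each edge uniformly over the two adjacent lattice squares, and let $\mathcal E_Q(u)$ be the energy in a square $Q$. The scale invariant Sobolev--Poincar\'e inequality gives
\begin{equation}\label{E:poinc}
\int_Q|u-u_Q|^2\le C\Big(\int_Q|\nabla u|\Big)^2\le C\mu(Q)\,\mathcal E_Q(u),
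\end{equation}
where $u_Q$ is the mean of $u$ on $Q$.

We now use a covering argument in the manner of Birman and Solomyak \cite{BS}. For large $n$, each point of $U$ is the centre of a square of $\mu$-mass $1/n$ lying well inside $D$. By Besicovitch's theorem, some family of these squares covers $U$ with bounded overlap, and such a family has at most $Cn$ members. If all the corresponding means vanish, \eqref{E:poinc} gives $\|Ju\|^2\le C\mathcal E(u)/n$. By the min-max principle, the $n$th eigenvalue of $JJ^*$ is at most $C/n$.

\paragraph{Step 3: conclusion.}
Divide $U$ into squares of a small side $\ell$, and let $P$ be the projection that averages over these squares. By \eqref{E:poinc}, $\|(1-P)J\|\le C\ell$ for small $\delta$. So the $n$th singular value of $(1-P)JJ^*$ is at most $C\min(\ell,1/n)$. Consequently the squared Hilbert--Schmidt norm of $JJ^*-PJJ^*P$ is at most $C\ell$.

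The kernel of $PJJ^*P$ is bounded by $C\ell^{-2}$. Hence the integral in \eqref{E:HS} is at most $C\ell+C\eps^2\ell^{-4}$ for small $\delta$. Letting $\eps\to0$ and then $\ell\to0$ proves \eqref{E:HS}, and Theorem \ref{T:field} completes the proof.\qed

\end{document}
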